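\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dz}{\partial_z}
\newcommand{\jump}[1]{\llbracket#1\rrbracket}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Bo}{\mathrm{Bo}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fK}{\mathfrak K}
\newcommand{\sn}{\mathsf n}
\newcommand{\sw}{\mathsf w}
\newcommand{\sq}{\mathsf q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
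\newcommand{\bl}{\mathbf l}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The sharp stability criterion for two-fluid interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the interface between two perfect irrotational fluids subject to gravity and weak surface tension. Lannes gave a sufficient condition under which the lifespan does not shrink with the surface tension. We find the exact threshold. It is Kelvin's linear condition, written at each point with the local shear, depths and pressure gradient. If it holds with a margin, solutions are bounded uniformly in the surface tension, the shallowness parameter, the density ratio and the depth ratio. The bounds last as long as the condition does, up to times of order $1/\eps$, where $\eps$ is the amplitude. If it fails at a single point, at high frequency, arbitrarily small perturbations of the data cause norm inflation in arbitrarily short time. For waves of small amplitude we deduce a condition on the initial data, with the optimal constant, for uniform bounds on the time scale $1/\eps$.
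\end{abstract}

\section{Introduction}

\subsection{General setting and overview of the results}

Two incompressible irrotational fluids of densities $\varrho^+>\varrho^-$, at rest at infinity, are separated by a graph $z=\zeta(t,X)$, $X\in\R^d$, with the heavier one below. The motion creates a jump of the tangential velocity. Without surface tension, the resulting Kelvin--Helmholtz instability makes the Cauchy problem ill-posed \cite{Ebin,KL}. A surface tension $\sigma>0$ restores well-posedness \cite{Am,AM,CCS,SZ}, but these results give a lifespan that vanishes with $\sigma$. Uniform bounds were obtained by Pusateri \cite{Pu} when $\varrho^-$ tends to zero fast enough with $\sigma$. For general densities they are due to Lannes \cite{L}, under the criterion
\begin{equation}\label{LC}
\inf_X\jump{-\dz P^\pm}>\frac{(\varrho^+\varrho^-)^2}{4\sigma(\varrho^++\varrho^-)^2}\,\mathfrak c(\zeta)\,\sup_X|\omega|^4 .
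\end{equation}
Here $\jump{\cdot}$ is the jump across the interface, $P^\pm$ is the pressure, $\omega$ is the jump of the horizontal velocity, and $\mathfrak c(\zeta)$ is defined through an operator norm. In dimensionless variables, the size of the right-hand side is a parameter $\Upsilon$, recalled in \eqref{Ups}. Three questions are left open by this result.

\begin{itemize}
\item[$\sharp1$] \emph{Sharpness.} Condition \eqref{LC} compares quantities taken at different points of the interface, and nothing is proved when it fails.
\item[$\sharp2$] \emph{Time scale.} Water waves of amplitude $\eps$ live for times of order $1/\eps$ \cite{AL}. For two fluids, \eqref{LC} gives times of order one. To reach $1/\eps$, \cite{L} needs a much stronger criterion, which in practice reads $\Upsilon\lesssim\eps^2$.
\item[$\sharp3$] \emph{Geometry.} The two depths are comparable in \cite{L}. Paulsen \cite{Pa} reached the time $1/\eps$ with one infinitely deep layer, for $d=1$, under an assumption that also forces $\Upsilon\lesssim\eps^2$.
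\end{itemize}

We answer these questions. Let $h^\pm(X)$ be the local depths, $\jump{{\bf U}^\pm}$ the jump of the full velocity, and $J=\sqrt{1+|\nabla\zeta|^2}$. The criterion is that, at every point $X$ and for every large wavenumber $k$,
\begin{equation}\label{KC}
J\jump{-\dz P^\pm}+\sigma k^2>\frac{\varrho^+\varrho^-\,k\,|\jump{{\bf U}^\pm}|^2}{\varrho^+\tanh(h^-k)+\varrho^-\tanh(h^+k)} .
\end{equation}
For a flat interface between uniform streams, this is the classical linear condition \cite{Ch,LM}. We prove the following, in any dimension and with no relation between the two depths, either of which may be infinite.

\begin{itemize}
\item If \eqref{KC} holds with a margin and $\Upsilon$ is bounded, the solution is uniformly bounded for times of order one. It remains so up to times of order $1/\eps$ unless the margin is lost (Theorem \ref{th1}).
\item If \eqref{KC} is violated with a margin at one point, no uniform bound holds. A fixed loss of derivatives does not help (Theorem \ref{th2}).
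\item For small $\eps$, the threshold for uniform bounds on the time scale $1/\eps$ is $\Upsilon\sup|\omega_\lin|^4=1$, where $\omega_\lin$ is the shear of the \emph{linear} solution (Theorem \ref{th3}). The requirement $\Upsilon\lesssim\eps^2$ of \cite{L,Pa} thus becomes $\Upsilon\lesssim1$, which is optimal.
\end{itemize}

When the capillary length is small compared with the depths, as it is in applications, \eqref{KC} reduces to the pointwise inequality
\begin{equation}\label{KCdeep}
J\jump{-\dz P^\pm}>\frac{(\varrho^+\varrho^-)^2}{4\sigma(\varrho^++\varrho^-)^2}\,|\jump{{\bf U}^\pm}|^4 ,
\end{equation}
which is weaker than \eqref{LC}. In the opposite regime, \eqref{KC} contains a long wave condition that \eqref{LC} does not detect.

We do not decide the case of equality in \eqref{KC}. We also require more regularity than \cite{L,Pa}. Our Sobolev index is a large integer depending only on $d$, which we have not computed, while these papers use five space-time derivatives.

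\subsection{The nondimensionalized equations}

We use the scaling of \cite[\S1.3]{L}. The amplitude $\eps$, the shallowness parameter $\mu=\delta^2$ and the inverse Bond number $\beta=1/\Bo$ belong to $(0,1]$. The relative densities satisfy $\rho^++\rho^-=1$ and $0\le\rho^-<\rho^+$. The relative depths $H^\pm\in(0,\infty]$ satisfy
\[
\rho^+/H^++\rho^-/H^-=1,\qquad\text{or else}\qquad \mu=1,\quad H^+=H^-=\infty .
\]
The first relation only fixes the vertical unit. We call $\eps,\mu,\beta,\rho^\pm,H^\pm$ \emph{the parameters}, and we set
\begin{equation}\label{Ups}
\Upsilon=\tfrac14(\rho^+\rho^-)^2\eps^4\mu\,\Bo,\qquad h^\pm=H^\pm\pm\eps\zeta,\qquad J=(1+\eps^2\mu|\nabla\zeta|^2)^{1/2}.
\end{equation}

The Dirichlet--Neumann operator $G^+$ of the lower layer is the positive operator defined by
\begin{equation}\label{DN}
(G^+\psi,\psi)=\min_{\Phi|_{z=\eps\zeta}=\psi}\ \int_{-H^+<z<\eps\zeta}|\nabla\Phi|^2+\mu^{-1}|\dz\Phi|^2 .
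\end{equation}
The operator $G^-$ is obtained by replacing $(\zeta,H^+)$ with $(-\zeta,H^-)$. Put
\[
G=\big(\rho^+(G^+)^{-1}+\rho^-(G^-)^{-1}\big)^{-1},\qquad \psi^\pm=\pm(G^\pm)^{-1}G\psi ,
\]
so that $\psi=\jump{\rho^\pm\psi^\pm}$, where $\jump{A^\pm}=A^+-A^-$. The vertical and horizontal velocities at the interface are
\[
w^\pm=\mu J^{-2}(G\psi+\eps\nabla\zeta\cdot\nabla\psi^\pm),\qquad V^\pm=\nabla\psi^\pm-\eps w^\pm\nabla\zeta .
\]
The two-fluid equations of \cite{L} then read
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\dt\zeta=G\psi,\\
&\dt\psi+\zeta+\tfrac\eps2\jump{\rho^\pm\big(|\nabla\psi^\pm|^2-\mu^{-1}J^2(w^\pm)^2\big)}=\beta\nabla\cdot(J^{-1}\nabla\zeta).
\end{aligned}\right.
\end{equation}
We also need
\begin{gather*}
w=\jump{\rho^\pm w^\pm},\qquad \omega=\jump{V^\pm},\qquad \fs^2=|\omega|^2+\eps^2\mu(\omega\cdot\nabla\zeta)^2,\\
\fa=1+\eps\jump{\rho^\pm(\dt+\eps V^\pm\cdot\nabla)w^\pm}.
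\end{gather*}
Time derivatives are computed from \eqref{eq}, so these are functions of $(\zeta,\psi)$ alone. The quantities $\fs$ and $\fa$ are the dimensionless forms of $|\jump{{\bf U}^\pm}|$ and $\jump{-\dz P^\pm}$.

\subsection{Description of the proofs and organization of the paper}

Section \ref{s2} sets up a pseudodifferential calculus that is uniform in the parameters. In Section \ref{s3} we factor the Dirichlet--Neumann operators through operators of order zero. As discovered in \cite{L}, their symbols must retain the contribution of the bottom. Our factorization does this for all depths at once.

Section \ref{s4} quasilinearizes the equations. The good unknown and the form of the linearized operator come from \cite{L}; we rederive them in our setting.

The theorems are stated and proved in Section \ref{sm}. The main new point concerns $\sharp2$. The shear oscillates on the time scale one, so the energy of capillary ripples varies at a rate of order one. Their \emph{wave action}, the energy divided by the frequency, is an adiabatic invariant, as is classical in formal wave theory \cite{BG}. We turn it into a symmetrizer whose time variation is $O(\eps)$.

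To avoid the time derivatives used in \cite{L}, we follow \cite{ABZ} and measure regularity with a symbol that Poisson commutes with the frequency. The instability proof shows that a bounded solution must be microlocally smoother along the growing mode, in the spirit of \cite{Me,LMX}. Section \ref{s6} specializes the criterion to three regimes.

\subsection{Basic notations}

We write $\jx=(1+|\xi|^2)^{1/2}$, $\Lambda=\langle D\rangle$, $|\cdot|_s$ for the $H^s(\R^d)$ norm, $|\cdot|_\infty$ for the supremum norm, and $(\cdot,\cdot)$ for the Hermitian product of $L^2$. A Fourier multiplier and its symbol have the same name. We use the standard quantization $\Op$ and the bracket $\{f,g\}=\partial_\xi f\cdot\partial_Xg-\partial_Xf\cdot\partial_\xi g$. \emph{Constants never depend on the parameters, except those marked with a star.}

\section{Preliminary results}\label{s2}

\subsection{Unknowns and weights}

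We always assume $h^\pm\ge h_0$ for a fixed $h_0>0$. In particular $H^\pm\ge h_0$. Define
\begin{gather*}
p_\pm^2=\delta^{-1}|\xi|\tanh(\delta H^\pm|\xi|),\qquad p^{-2}=\rho^+p_+^{-2}+\rho^-p_-^{-2},\qquad r_\pm=p/p_\pm,\\
b=(1+\beta|\xi|^2)^{1/2},\qquad \sn=bp .
\end{gather*}
Thus $\rho^+r_+^2+\rho^-r_-^2=1$, and $\sn$ is the linear frequency at rest. Our unknown is
\[
U=(b\zeta,\ p\psi)\in H^s\times H^s ,
\]
and we write \eqref{eq} as $\dt U=F(U)$. Its linear part is the skew-adjoint operator
\[
F_0=\sn\,\mathbb J,\qquad \mathbb J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
For an even integer $N$, the good unknown and the energy are
\begin{equation}\label{energy}
u=\big(b\Lambda^N\zeta,\ p(\Lambda^N\psi-\eps w\Lambda^N\zeta)\big),\qquad \cE_N(U)=|u|_0+|U|_{N-1}.
\end{equation}

We use the weights
\[
m=(1+\delta|\xi|)^{1/2},\qquad \varpi=\frac{b\jx}{m},\qquad \vartheta=\frac{\eps m}{b},\qquad \theta=\frac{\eps+\eps^2\rho^-m^2}{b^2}.
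\]
They satisfy
\begin{equation}\label{w1}
\jx^{1/2}\lesssim\varpi\lesssim\jx^2,\quad \vartheta\varpi=\eps\jx,\quad \vartheta\lesssim\eps\jx^{1/2}\lesssim\eps\varpi,\quad \theta\varpi\lesssim\eps\jx^2 .
\end{equation}
Since $\eps^2\rho^+\rho^-\delta=2\sqrt{\Upsilon\beta}$ and $\rho^+\ge1/2$, a bound on $\Upsilon$ gives $\eps^2\rho^-m^2\lesssim b$. Hence
\begin{equation}\label{w2}
\Upsilon\le M\quad\Longrightarrow\quad\theta\lesssim\min(1,\vartheta).
\end{equation}

We have $|\xi|^2/p_\pm^2=\delta|\xi|\coth(\delta H^\pm|\xi|)\approx\delta|\xi|+1/H^\pm$. Therefore $r_\pm\lesssim1$, and $|\xi|/p\approx m$ for $|\xi|\ge1/2$. Both $p$ and $|\xi|/p$ are bounded for $|\xi|\le1$. The function $y\coth y$ has logarithmic derivative $y\partial_y\log$ in $[0,1]$, and $|(y\partial_y)^j(y\coth y)|\lesssim y\coth y$. Consequently, viewing $\sn$ as a function of $|\xi|$,
\begin{equation}\label{logn}
t\mapsto\log\sn(e^t)\ \text{ has derivative in }[\tfrac12,2]\text{ and bounded higher derivatives.}
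\end{equation}

\subsection{Uniform classes of operators}

A smooth map $U\mapsto f(U)$, defined for $U\in H^\infty$ and valued in a normed space, is \emph{controlled} if for each $j\ge0$ there is an $r$ such that
\[
\|d^jf(U)(U_1,\dots,U_j)\|\le C(|U|_r)\,|U_1|_r\cdots|U_j|_r .
\]
It is \emph{regular} if $r$ can be taken independent of $j$. Products of regular maps are regular. So are their inverses, when these are bounded by some $C(|U|_r)$.

Constants may depend on $h_0$, on $N$, and on the numbers $M,\kappa,R$ in our statements. \emph{The exponents $r$ depend on none of these.} Every proof below uses finitely many controlled bounds, and these extend by density to $U\in H^r$ for $r$ large. A lower bound ``$\ge c$'' means that $1/c\le C(|U|_r)$.

A \emph{weight} is a positive function $\sw(\xi)$, possibly depending on the parameters, such that
\[
\sw(\xi)\le C\,\sw(\xi')\big(\jx/\langle\xi'\rangle+\langle\xi'\rangle/\jx\big)^C .
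\]
A symbol $a$, depending on $U$, belongs to $S(\sw)$ if each $\sw^{-1}\jx^{|\alpha'|}\partial_X^\alpha\partial_\xi^{\alpha'}a$ is controlled in $L^\infty$. An operator $A$ belongs to $\Psi(\sw)$ if, for every $j$,
\[
A=\Op(a_j)+R_j,\qquad a_j\in S(\sw),\qquad \sw(0)^{-1}R_j\ \text{ controlled in }\mathcal L(H^{-j},H^j).
\]
It has \emph{principal symbol} $a\in S(\sw)$ if $A-\Op(a)\in\Psi(\sw/\jx)$. We specify principal symbols only for $|\xi|\ge1$, and extend them smoothly, keeping their class and lower bounds. Symbols may take values in the bounded operators between Hilbert spaces.

The remainders $R_j$ absorb bounded multipliers supported near $\xi=0$. Thus
\begin{equation}\label{mult}
r_\pm\in\Psi(1),\qquad p\in\Psi(\jx/m),\qquad p^{-1}\nabla,\ p_\pm^{-1}\nabla\in\Psi(m),\qquad\sn\in\Psi(\varpi).
\end{equation}

\begin{lemma}\label{calc}
Let $A_i\in\Psi(\sw_i)$ have principal symbols $a_i$, $i=1,2$.
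\begin{enumerate}
\item $A_1^*\in\Psi(\sw_1)$ and $A_1A_2\in\Psi(\sw_1\sw_2)$, with principal symbols $a_1^*$ and $a_1a_2$.
\item If $a_1$ is scalar, then $[A_1,A_2]\in\Psi(\sw_1\sw_2/\jx)$. If moreover $A_1=\Op(a_1)$, this commutator has principal symbol $-i\{a_1,a_2\}$.
\item Elements of $\Psi(\jx^t)$ are controlled in $\mathcal L(H^{s+t},H^s)$.
\item If $A=A^*$ and $A-\Op(a)\in\Psi(\jx^{-1/2})$, with $a\in S(1)$ and $a=a^*\ge2c$, then $A+C\Lambda^{-4}\ge c$ for some $C$.
\item If $A=A^*\in\Psi(1)$ and its principal symbol $a$ are both $\ge c$, then $A^{-1}\in\Psi(1)$, with principal symbol $a^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three points are the symbolic calculus and $L^2$ boundedness for the metric $|dX|^2+|d\xi|^2/\jx^2$; see \cite[\S\S18.5--18.6]{Ho}. There, each seminorm of the result is bounded by finitely many seminorms of the data, and Hilbert-valued symbols are allowed. For the fourth point, compare $A-\frac32c$ with $B^*B$, where $B=\Op((a-\frac32c)^{1/2})$, and interpolate.

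For the last point, write $A\Op(a^{-1})=1-R$ with $R\in\Psi(\jx^{-1})$, and set $B=\Op(a^{-1})(1+R+\dots+R^{j-1})$. Then
\[
A^{-1}=B+B^*R^j+(R^j)^*A^{-1}R^j ,
\]
and the last term maps $H^{-j}$ to $H^j$. The derivatives of $A^{-1}$ in $U$ are sums of products of $A^{-1}$ and derivatives of $A$.
\end{proof}

\section{Symbolic analysis of the Dirichlet--Neumann operators}\label{s3}

The intrinsic wavenumber on the interface is
\[
k(X,\xi)=\big(|\xi|^2-\eps^2\mu J^{-2}(\xi\cdot\nabla\zeta)^2\big)^{1/2},\qquad |\xi|/J\le k\le|\xi| .
\]

\begin{proposition}\label{propG}
One has $G^\pm=p_\pm\Gamma^\pm p_\pm$ and $G=p\Gamma p$, where $\Gamma^\pm$ and $\Gamma$ are self-adjoint and $\ge c$. If $A$ is one of these three operators or its inverse, then $\eps^{-1}(A-1)$ belongs to $\Psi(1)$, has a principal symbol, and is regular in every $\mathcal L(H^s)$.

The resulting principal symbols $\gamma^\pm,\gamma$ of $\Gamma^\pm,\Gamma$ are real and $\ge c$. They depend on $X$ only through $\zeta(X)$ and $\nabla\zeta(X)$, and $\gamma^{-1}=\sum\rho^\pm r_\pm^2/\gamma^\pm$. For $|\xi|\ge1$,
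\begin{equation}\label{gsym}
p_\pm^2\gamma^\pm=\delta^{-1}Jk\tanh(\delta h^\pm k)\,\big(1+O(|\xi|^{-1})\big).
\end{equation}
\end{proposition}

\begin{proof}
We treat $G^+$; the operator $G^-$ follows by reflection.

\emph{Step 1. Flattening.} We work on a set where $|\zeta|_\infty\le M_0$. Let $I=(-H^+,0)$, $H'=\min(H^+,2M_0+2)$ and $\chi(z)=\max(0,1+z/H')$. The map $(X,z)\mapsto(X,z+\eps\chi\zeta)$ sends $\R^d\times I$ onto the lower fluid, with Jacobian $\jmath=1+\eps\chi'\zeta\ge c$. The integral in \eqref{DN} becomes $(PW\phi,W\phi)$, where $W=(\nabla,\delta^{-1}\dz)$ and
\[
P=\begin{pmatrix}\jmath\,\mathrm{Id}&-\eps\delta\chi\nabla\zeta\\-\eps\delta\chi\nabla\zeta^T&(1+\eps^2\mu\chi^2|\nabla\zeta|^2)/\jmath\end{pmatrix}.
\]
We regard $P$ as a function of $X$ with values in $\mathcal L(\mathcal H)$, where $\mathcal H=L^2(I;\mathbb C^{d+1})$. Then $P\ge c$ and $P-1\in S(\eps)$.

\emph{Step 2. Factorization.} For $\xi\neq0$, let $W(\xi)=(i\xi,\delta^{-1}\dz)$, acting on $H^1(I)$. Let $W_0(\xi)$ be its restriction to $\{\varphi(0)=0\}$, and let $\Pi(\xi)=W_0(W_0^*W_0)^{-1}W_0^*$ be the orthogonal projection onto the range of $W_0$. If $\varphi(0)=1$, the vector $(1-\Pi)W\varphi$ does not depend on $\varphi$. Its squared norm is the flat minimum $p_+^2$. We write this vector as $p_+e(\xi)$, so that $\|e\|=1$ and $\Pi e=0$.

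Fix $\xi_0\ne0$ and give $H^1(I)$ the norm $\|W(\xi_0)\cdot\|_{\mathcal H}$. The map $W(\xi)$ is affine in $\xi$, and $\|W(\xi)-W(\xi_0)\|\le|\xi-\xi_0|/|\xi_0|$. Use the formulas above, with $\varphi$ the minimizer at $\xi_0$. They show that the derivatives of order $j$ of $\Pi$ and $e$ at $\xi_0$ are $O(|\xi_0|^{-j})$, whatever $\delta$ and $H^+$ are. Hence $\Pi(D)$ and $e(D)$ belong to $\Psi(1)$.

The fields $W\phi$ with $\phi|_{z=0}=\psi$ are the fields $e(D)p_+\psi+f$ with $f\in\operatorname{Ran}\Pi(D)$. Minimizing over $f$ gives $G^+=p_+\Gamma^+p_+$, with $\Gamma^+\ge c$ and
\[
\Gamma^+-1=e^*(P-1)e-e^*(P-1)\Pi\,Q^{-1}\,\Pi(P-1)e,\qquad Q=\Pi P\Pi+1-\Pi\ge c .
\]
Lemma \ref{calc} gives the assertions on $\Gamma^+$ and its inverse. Regularity follows from that of $\eps^{-1}(P-1)$. The assertions on $\Gamma$ follow from
\[
\Gamma^{-1}=\sum\rho^\pm r_\pm(\Gamma^\pm)^{-1}r_\pm,\qquad\sum\rho^\pm r_\pm^2=1 .
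\]

\emph{Step 3. The symbol.} The symbol $\gamma^+$ is given by the formula for $\Gamma^+$ with $X$ frozen. Let $y\in(0,h^+)$ be the vertical distance below the interface. Then $p_+^2\gamma^+$ is the minimum, over $\varphi(0)=1$, of
\[
q_\chi(\varphi)=\int_0^{h^+}|i\xi\varphi+\eps\chi\nabla\zeta\,\varphi'|^2+\mu^{-1}|\varphi'|^2\,dy ,
\]
where $0\le1-\chi\lesssim\min(1,y)$.

Let $q_1$ be this form with $\chi$ replaced by $1$. The substitution $\varphi=\tilde\varphi\exp(-i\eps\mu J^{-2}\xi\cdot\nabla\zeta\,y)$ turns $q_1$ into $\int\mu^{-1}J^2|\tilde\varphi'|^2+k^2|\tilde\varphi|^2$. So its minimum is
\[
q_1(\varphi_1)=\delta^{-1}Jk\tanh(\delta h^+k/J),
\]
and $|W\varphi_1|^2$ is comparable to a constant multiple of $e^{-2\delta ky/J}$.

Both forms are comparable to $\int|W\varphi|^2$, and
\[
|(q_\chi-q_1)(\varphi,\phi)|\lesssim\delta\int(1-\chi)|W\varphi|\,|W\phi| .
\]
Since $\int y|W\varphi_1|^2\lesssim(\delta|\xi|)^{-1}q_1(\varphi_1)$, we get $|q_\chi(\varphi_1)-q_1(\varphi_1)|\lesssim q_1(\varphi_1)/|\xi|$. If $\varphi_\chi$ minimizes $q_\chi$, the two Euler--Lagrange equations give
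\[
q_\chi(\varphi_1)-q_\chi(\varphi_\chi)=q_\chi(\varphi_1-\varphi_\chi)=(q_\chi-q_1)(\varphi_1,\varphi_1-\varphi_\chi).
\]
By the Cauchy--Schwarz inequality, this is also $O(q_1(\varphi_1)/|\xi|)$.

Finally, $J-1\lesssim\mu$ and $y\partial_y\log\tanh y\lesssim(1+y)^{-1}$. Removing $J$ from the hyperbolic tangent therefore costs a relative error $O(\mu/(1+\delta|\xi|))=O(|\xi|^{-1})$.
\end{proof}

We have $\nabla\psi^\pm=\pm(p_\pm^{-1}\nabla)(\Gamma^\pm)^{-1}r_\pm\Gamma p\psi$. It follows that $V^\pm$ and $\mu^{-1}w^\pm$ are regular in every $H^s$, and that
\begin{equation}\label{FN}
F(U)=F_0U+\eps\cN(U),\qquad\cN\ \text{ regular in every }H^s .
\end{equation}
For a function $A$ of $U$ we write
\[
\dot A=dA(U)F(U),\qquad\partial_jA=dA(U)\partial_jU .
\]
These operations preserve the classes $S(\sw)$ and $\Psi(\sw)$. In particular, $(\eps\mu)^{-1}(\fa-1)$ is regular in every $H^s$.

\section{Quasilinearization of the equations}\label{s4}

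\subsection{The linearized operator}

Let
\[
\bC=\begin{pmatrix}0&0\\ \eps\,p\,w\,b^{-1}&0\end{pmatrix},\qquad\bB=1-\bC .
\]
Then $\bB^{-1}=1+\bC$ and $u=\bB\Lambda^NU$. Since $w\in S(\mu)$ and $\mu\jx\lesssim m^2$, we have $\bC\in\Psi(\vartheta)$. Next, put
\begin{gather*}
M^\pm=\rho^\pm(G^\pm)^{-1},\qquad D^\pm\eta=\nabla\cdot(\eta V^\pm),\qquad K=J^{-3}(J^2\,\mathrm{Id}-\eps^2\mu\nabla\zeta\otimes\nabla\zeta),\\
\cT=G(M^+D^++M^-D^-),\qquad \cI=(D^+-D^-)^*M^+GM^-(D^+-D^-),\\
\cA_0=b^{-1}(1-\beta\nabla\cdot K\nabla)b^{-1},\qquad\cA_1=b^{-1}(\fa-1-\eps^2\cI)b^{-1}.
\end{gather*}

\begin{proposition}\label{proplin}
One has $\bB\,dF(U)\,\bB^{-1}=\bL+\dot\bC$, where $\bL=\bL^{(0)}+\bL^{(1)}$ and
\[
\bL^{(0)}=\begin{pmatrix}0&\sn\Gamma\\-\sn\cA_0&0\end{pmatrix},\qquad
\bL^{(1)}=\begin{pmatrix}-\eps b\cT b^{-1}&0\\-\sn\cA_1&\eps p\cT^*p^{-1}\end{pmatrix}.
\]
\end{proposition}

\begin{proof}
Let $\psi_1,\psi_2$ be fixed traces, whose harmonic extensions have velocities $(V_i,w_i)$ at the interface. Differentiating the Dirichlet integral in the direction $\eta$ gives, for any depth,
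\[
(dG^+(\eta)\psi_1,\psi_2)=\eps\!\int\!\eta\,(V_1\cdot V_2+\mu^{-1}w_1w_2)-\eps(\eta w_1,G^+\psi_2)-\eps(\eta w_2,G^+\psi_1).
\]
Since $G^+\psi_1=\mu^{-1}w_1-\eps V_1\cdot\nabla\zeta$, this is the formula of \cite{L05},
\[
dG^+(\eta)\psi_1=-\eps G^+(\eta w_1)-\eps\nabla\cdot(\eta V_1).
\]
The same formula holds for $-G^-$.

Consider a variation $(\eta,\psi')$ of $(\zeta,\psi)$, and denote the induced variations by primes. Set $\phi^\pm=(\psi^\pm)'-\eps w^\pm\eta$, $\phi=\jump{\rho^\pm\phi^\pm}=\psi'-\eps w\eta$, and $f=(G\psi)'$. From $G\psi=\pm G^\pm\psi^\pm$ we get
\[
\pm\rho^\pm\phi^\pm=M^\pm(f+\eps D^\pm\eta).
\]
Adding these two identities gives $f=G\phi-\eps\cT\eta$, which is the first row.

For the second row, a direct computation gives
\[
\tfrac12\big(|\nabla\psi^\pm|^2-\mu^{-1}J^2(w^\pm)^2\big)'=V^\pm\cdot\nabla\phi^\pm+\eps\eta\,V^\pm\cdot\nabla w^\pm-w^\pm f .
\]
Therefore
\[
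(\dt\psi)'-\eps wf=-(\fa-\eps\dot w-\beta\nabla\cdot K\nabla)\eta-\eps\jump{\rho^\pm V^\pm\cdot\nabla\phi^\pm}.
\]
We have $V^\pm\cdot\nabla=-(D^\pm)^*$, $D^\pm-\cT=\pm GM^\mp(D^+-D^-)$ and $M^+GM^-=M^-GM^+$. Hence
\[
-\jump{\rho^\pm V^\pm\cdot\nabla\phi^\pm}=\sum(D^\pm)^*M^\pm\big(G\phi+\eps(D^\pm-\cT)\eta\big)=\cT^*\phi+\eps\cI\eta .
\]
It remains to conjugate by $\diag(b,p)$.
\end{proof}

By Proposition \ref{propG} and \eqref{mult}, we have $\cT=p\cT'$ with $\cT'\in\Psi(m)$, and $\cI\in\Psi(\rho^-m^2)$. This gives the following facts.
\begin{itemize}
\item The two diagonal entries of $\bL$ belong to $\Psi(\eps\jx)$. They have the \emph{same} principal symbol $-i\eps\tau$, where $\tau=\gamma\sum\rho^\pm r_\pm^2V^\pm\cdot\xi/\gamma^\pm$ is real.
\item $\cA_0-1\in\Psi(\eps)$, and $\cA_0$ has principal symbol $a_0=(1+\beta k^2/J)/b^2\ge c$.
\item $\cA_1\in\Psi(\theta)$, with a real principal symbol $a_1$.
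\end{itemize}
In particular $\bL^{(0)}-F_0\in\Psi(\eps\varpi)$ and $\bL-F_0\in\Psi(\eps\jx^2)$. The principal symbol of $\bL$ is
\begin{equation}\label{symL}
\bl=-i\eps\tau+\sn\begin{pmatrix}0&\gamma\\-a&0\end{pmatrix},\qquad a=a_0+a_1 .
\end{equation}
The symbol of $\cI$ is $\rho^+\rho^-(\omega\cdot\xi)^2/(\rho^+p_-^2\gamma^-+\rho^-p_+^2\gamma^+)$. So \eqref{gsym} yields
\begin{equation}\label{syma}
a=\frac1{Jb^2}\Big(J\fa+\beta k^2-\frac{\eps^2\rho^+\rho^-\,\delta\,(\omega\cdot\xi)^2/k}{\rho^+\tanh(\delta h^-k)+\rho^-\tanh(\delta h^+k)}\Big)+O\Big(\frac{\theta}{|\xi|}\Big).
\end{equation}

\subsection{The quasilinear system}

Define
\[
\bL_N=\bL-N\sum_{j=1}^d(\partial_j\bL)\,\partial_j\Lambda^{-2}.
\]

\begin{proposition}\label{propQL}
Let $\ell\in\mathbb N$, and let $N$ be even and large enough in terms of $d$ and $\ell$. Then
\begin{equation}\label{QL}
\dot u=(\bL_N+\bR)u+f,\qquad\bR\in\Psi(\eps),\qquad|f|_{\ell+1}\le\eps\,C(|U|_{N-1}).
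\end{equation}
The exponents $r$ in the bounds for $\bR$ do not depend on $N$.
\end{proposition}

\begin{proof}
We have $\dot u=\bB\Lambda^NF(U)-\dot\bC u$. Since $F$ commutes with translations and $\Lambda^N$ is a differential operator, the chain rule gives
\[
\Lambda^NF(U)=dF\,\Lambda^NU-N\sum_j(\partial_jdF)\,\partial_j\Lambda^{N-2}U+\eps(\cN-d\cN\,U)+\Sigma .
\]
Here $\Sigma$ is a linear combination of terms $d^jF(\partial^{\alpha_1}U,\dots,\partial^{\alpha_j}U)$ with $j\ge2$, $1\le|\alpha_i|\le N-2$ and $\sum|\alpha_i|\le N$. By Proposition \ref{proplin}, $\bB\,dF\,\Lambda^NU-\dot\bC u=\bL u$.

\emph{Terms of low order.} Let $L-1\geq2$ be a regularity exponent for $\cN$ in $H^{\ell+2}$, and assume $N\ge2L$. We put in $f$ the term $\eps\bB(\cN-d\cN\,U)$ and the images under $\bB$ of all terms of $\Sigma$ with $\max|\alpha_i|\le N-L$. The bound on $f$ follows from \eqref{FN}.

\emph{Two conjugation formulas.} Call an operator \emph{lower} if only its lower left entry is nonzero. A product of two lower operators vanishes. Thus, for a scalar multiplier $Q$,
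\begin{equation}\label{conjQ}
\bB Q\bB^{-1}=Q+[Q,\bC].
\end{equation}
Let $\bL'=\bL+\dot\bC$, and differentiate $dF=\bB^{-1}\bL'\bB$ a number $j\geq1$ of times. The operator $\bB\,d^j(dF)\,\bB^{-1}$ equals $d^j\bL'$ plus terms of the forms $\bC_1\bL_1'$, $\bL'_1\bC_1$ and $\bC_1\bL_1'\bC_2$. Here $\bC_i$ and $\bL_1'$ denote derivatives, of any order, of $\bC$ and $\bL'$. These products do not involve the lower left entry of $\bL'_1$. By \eqref{w1}, they belong to $\Psi(\eps\jx+\eps\vartheta\jx)$. Hence
\begin{equation}\label{conjd}
\bB\,d^j(dF)\,\bB^{-1}\in\Psi(\eps\jx^2)\qquad(j\ge1).
\end{equation}

\emph{The other terms of $\Sigma$.} They have one index, say $\alpha_1$, with $N-L<|\alpha_1|\le N-2$, and the remaining indices have total length less than $L$. By \eqref{conjQ},
\[
\bB\partial^{\alpha_1}U=\bB\,\partial^{\alpha_1}\Lambda^{-N}\,\bB^{-1}u
\]
is an element of $\Psi(\jx^{-2})$ applied to $u$. By \eqref{conjd}, these terms contribute to $\bR u$. Their coefficients involve fewer than $L$ additional derivatives of $U$, so the exponents $r$ do not depend on $N$.

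\emph{The subprincipal term.} We have
\[
\bB(\partial_jdF)\bB^{-1}=\partial_j\bL+\partial_j\dot\bC+[\partial_j\bC,\bL'] .
\]
The last two terms belong to $\Psi(\eps\jx)$. For the commutator, the upper right entry of $\bL'$ contributes $\Psi(\vartheta\varpi)$, and the lower left entry contributes nothing. The diagonal part has a scalar principal symbol, so it contributes $\Psi(\eps\vartheta)$.

Now apply \eqref{conjQ} to $Q=\partial_j\Lambda^{-2}$. The operator $[Q,\bC]\in\Psi(\vartheta\jx^{-2})$ is lower, so it meets only the second column of $\partial_j\bL$. That column belongs to $\Psi(\eps\varpi+\eps\jx)$, and the product belongs to $\Psi(\eps)$. Therefore
\[
\bB(\partial_jdF)\partial_j\Lambda^{N-2}U=(\partial_j\bL)\partial_j\Lambda^{-2}u+\bR_ju,\qquad\bR_j\in\Psi(\eps).\qedhere
\]
\end{proof}

\section{Main results}\label{sm}

\subsection{The stability criterion}

For $X\in\R^d$ and $k>0$, define the \emph{Kelvin function}
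\[
\fK(X,k)=\frac1{1+\beta k^2}\Big(J\fa+\beta k^2-\frac{\eps^2\rho^+\rho^-\,\delta k\,\fs^2}{\rho^+\tanh(\delta h^-k)+\rho^-\tanh(\delta h^+k)}\Big).
\]
Its positivity is the dimensionless form of \eqref{KC}. The margin of stability above the wavenumber $R$ is
\[
\fd_R(U)=\inf_{X\in\R^d,\ k\ge R}\fK(X,k).
\]

For fixed $X$ and $k$, the maximum of $(\omega\cdot\xi)^2$ on the ellipsoid $k(X,\xi)=k$ is $k^2\fs^2$. So the minimum on this ellipsoid of the bracket in \eqref{syma} is $(1+\beta k^2)\fK(X,k)$. Thus $\fK$ governs the sign of $a$ at high frequency.

Set $y=\sqrt\beta\,k$. The inequalities $1\le\coth x\le1+1/x$ give
\begin{equation}\label{Kpoly}
\begin{gathered}
(1+y^2)\,\fK=J\fa+y^2-2\sqrt\Upsilon\,\fs^2y-\mathcal R,\\
0\le\mathcal R\le\frac{\eps^2\rho^+\rho^-\fs^2}{h_0}=\frac{2\fs^2}{h_0}\sqrt{\frac{\Upsilon}{\mu\Bo}} .
\end{gathered}
\end{equation}
We also have $\partial_h\log\tanh(\delta hk)\le1/h$. Hence, when $\Upsilon\le M$, the margin $\fd_R$ is uniformly Lipschitz on bounded sets of $H^r$, for some $r$.

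\subsection{Existence of stable solutions}

\begin{theorem}\label{th1}
There is $N_0=N_0(d)$ with the following property. Let $N\ge N_0$ be even and let $M,h_0,\kappa,R>0$. There exist $T,C>0$, depending only on $d,N,M,h_0,\kappa,R$, such that the following holds for all values of the parameters. If $U^0\in H^N$ and
\[
\Upsilon\le M,\qquad\cE_N(U^0)\le M,\qquad h^\pm\ge h_0,\qquad\fd_R(U^0)\ge\kappa ,
\]
then \eqref{eq} has a unique solution $U\in L^\infty([0,T^*];H^N)\cap C([0,T^*];H^{N-1})$ with data $U^0$, where $T\le T^*\le T/\eps$. It satisfies $\cE_N(U(t))\le C$ and $h^\pm\ge h_0/2$. Moreover,
\[
\text{either}\quad T^*=T/\eps\quad\text{or}\quad\fd_R(U(T^*))=\kappa/2 .
\]
\end{theorem}

\begin{remark}
Taking $y=\sqrt\Upsilon\fs^2$ in \eqref{Kpoly} shows that $\fd_R>0$ implies $\Upsilon\fs^4\le\max(R^2,J\fa)$. The bound on $\Upsilon$ is therefore automatic when the shear has size one, as the scaling intends. For fixed parameters, $\fK\to1$ as $k\to\infty$, so the theorem also contains local well-posedness without any criterion.
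\end{remark}

\subsection{Necessity of the criterion}

Consider a sequence of parameters and of data. We say that the data \emph{inflate on $[0,t_n]$} if no subsequence has solutions on $[0,t_n]$ with $\cE_N$ bounded uniformly in $n$ and $t$.

\begin{theorem}\label{th2}
Let $\ell\in\mathbb N$, and let $N\ge N_1(d,\ell)$ be even. Consider a sequence of parameters and data $U_n^0$, bounded in $H^{N+\ell+2}$, with $h^\pm\ge h_0$. Suppose that there are $\kappa,M>0$, points $X_n$ and wavenumbers $k_n\to\infty$ such that
\[
\fK[U_n^0](X_n,k_n)\le-\kappa,\qquad\sqrt{\Upsilon_n}\,y_n\le M(1+y_n^2),\qquad y_n=\sqrt{\beta_n}\,k_n .
\]
Then there are data $\widetilde U_n^0$, with the same initial interfaces and with $|\widetilde U_n^0-U_n^0|_{N+\ell}\to0$, that inflate on $[0,k_n^{-1/4}]$.
\end{theorem}

The second condition holds whenever $\Upsilon_n$ is bounded. In that case, let
\[
\fd_\infty=\lim_{R\to\infty}\ \liminf_{n\to\infty}\ \fd_R(U_n^0).
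\]
If $\fd_\infty>0$, Theorem \ref{th1} applies, for large $n$, to all data near $U_n^0$. If $\fd_\infty<0$, Theorem \ref{th2} applies to a subsequence. This answers $\sharp1$.

\subsection{Persistence over large times}

Let $(b\zeta_\lin,p\psi_\lin)(t)=e^{tF_0}U^0$ be the linear solution, and let $\omega_\lin=(r_+^2+r_-^2)\nabla\psi_\lin$ be its shear.

\begin{theorem}\label{th3}
Let $N$ be even and large enough in terms of $d$, and let $0<\kappa<1$.
\begin{enumerate}
\item Assume the hypotheses of Theorem \ref{th1} and, for some $T_0>0$,
\[
\Upsilon\sup_{0\le t\le T_0/\eps}|\omega_\lin(t)|_\infty^4\le1-\kappa .
\]
Then the solution exists on $[0,T'/\eps]$, with $\cE_N(U(t))\le C'$. The constants $T',C'>0$ depend only on $d,N,M,h_0,\kappa,R,T_0$.
\item Consider a sequence with $\eps_n\to0$, $\Upsilon_n\le M$, $H^\pm_n\ge h_0$, and $U_n^0$ bounded in $H^{N+1}$. Suppose that for some $X_n$, and some $t_n\ge0$ with $\eps_nt_n\to0$,
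\[
\Upsilon_n|\omega_{\lin,n}(t_n,X_n)|^4\ge1+\kappa .
\]
Then there are data $\widetilde U_n^0$, with $\cE_N(\widetilde U_n^0)$ bounded and $|\widetilde U^0_n-U^0_n|_{N-1/2}\to0$, that inflate on $[0,t_n+1]$.
\end{enumerate}
\end{theorem}

Since $e^{tF_0}$ is unitary, the additional hypothesis of the first part holds as soon as $\Upsilon\le c(M,h_0)$. The second part shows that the constant $1$ is optimal. It also shows that the criterion at $t=0$ alone cannot give uniform bounds on the time scale $1/\eps$: one may have $\psi^0=0$, hence no initial shear.

\subsection{A symmetrizer based on the wave action}

Assume $\Upsilon\le M$. For $r$ large enough, independent of $N$, let
\[
\mathcal V=\{|U|_r<M+2,\ \inf h^\pm>h_0/4,\ \fd_R(U)>\kappa/4\}.
\]

\begin{proposition}\label{propS}
For each even $N\ge0$ there is a self-adjoint $\bS_N\in\Psi(1)$, defined for $U\in\mathcal V$, such that
\[
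c\le\bS_N\le C,\qquad\dot\bS_N+\bS_N\bL_N+\bL_N^*\bS_N\in\Psi(\eps).
\]
\end{proposition}

\begin{proof}
By \eqref{w1} and \eqref{w2},
\begin{equation}\label{w3}
\theta\lesssim1,\qquad\theta\varpi\lesssim\eps\jx,\qquad\theta/\varpi\lesssim\eps,\qquad\theta/\jx\lesssim\eps .
\end{equation}
In particular $\bL^{(1)}\in\Psi(\eps\jx)$.

\emph{Step 1. The wave action.} By \eqref{syma} and the criterion, $a\ge c$ for $|\xi|\ge R'$, where $R'\ge1$ is uniform on $\mathcal V$. Multiply $a_1$ by a cutoff with values in $[0,1]$, equal to $0$ for $|\xi|\le R'$ and to $1$ for $|\xi|\ge2R'$. The result is still a principal symbol of $\cA_1$, and now $a=a_0+a_1\ge c$ everywhere. Set
\[
s=\sqrt{\frac{a_0}a}\,\diag(a,\gamma),\qquad s^{(1)}=s-\diag(a_0,\gamma),\qquad
s^{(2)}=\frac{\dot a_1}{4a\,\sn}\sqrt{\frac{a_0}a}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The factor $\sqrt{a_0/a}$ is the ratio of the frequencies $\sn\sqrt{a_0\gamma}$ and $\sn\sqrt{a\gamma}$. We have $s^{(1)}\in S(\theta)$ and $s^{(2)}\in S(\theta/\varpi)$. Let $\bS^{(i)}$ be the self-adjoint part of $\Op(s^{(i)})$, and put
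\[
\bS^{(0)}=\diag(\cA_0,\Gamma),\qquad\bS=\bS^{(0)}+\bS^{(1)}+\bS^{(2)}.
\]
We claim that
\begin{equation}\label{claimS}
\dot\bS+\bS\bL+\bL^*\bS\in\Psi(\eps).
\end{equation}

The operator $\bS^{(0)}\bL^{(0)}$ is exactly skew-adjoint. The operators $\dot\bS^{(0)}$ and $\dot\bS^{(2)}$ belong to $\Psi(\eps)$.

By \eqref{w3}, the operator $\bS^{(0)}\bL^{(1)}+\bS^{(1)}\bL$ belongs to $\Psi(\eps\jx)$. Its principal symbol is $s\bl-\diag(a_0,\gamma)\bl^{(0)}$, where $\bl^{(0)}$ is the symbol of $\bL^{(0)}$. This is skew-Hermitian, because
\[
s\bl=-i\eps\tau s+\sn\gamma\sqrt{aa_0}\;\mathbb J .
\]
So the self-adjoint part of this operator belongs to $\Psi(\eps)$. The same holds for the product of $\bS^{(2)}$ with the diagonal part of $\bL$, whose principal symbol is $-i\eps\tau s^{(2)}$.

Two terms remain. The off-diagonal part of $\bL$ belongs to $\Psi(\varpi)$. Its product with $\bS^{(2)}$, plus the adjoint, belongs to $\Psi(\theta)$ and has principal symbol
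\[
\frac{\dot a_1}{2a}\sqrt{\frac{a_0}a}\,\diag(-a,\gamma).
\]
On the other hand, $\dot a_0$ and $\dot\gamma$ belong to $S(\eps)$, so
\[
\dot s^{(1)}=\frac{\dot a_1}{2a}\sqrt{\frac{a_0}a}\,\diag(a,-\gamma)\quad\text{modulo }S(\eps).
\]
These two symbols cancel, and the remainders belong to $\Psi(\theta/\jx)\subset\Psi(\eps)$. This proves \eqref{claimS}.

\emph{Step 2. Removal of the subprincipal term.} Let $l_1=\sn\gamma$ and $l_2=\sn a_0$, so that $l_1$ and $-l_2$ are the entries of $\bl^{(0)}$. For $|\xi|\ge1$, define $k_*(X,\xi)$ by $\sn(k_*)=\sqrt{l_1l_2}$. By \eqref{logn}, $\log(k_*/|\xi|)\in S(\eps)$. Put
\[
\sq=\langle k_*\rangle^N,\qquad\sq_0=\jx^{-N}\sq,\qquad\sq_1=i\jx^{-N}\{\sq,\log l_1\}.
\]
Then $\sq_0\ge c$, $\sq_0-1\in S(\eps)$ and $\sq_1\in S(\eps/\jx)$. Since $\sq$ is a function of $l_1l_2$, we also have $\sq_1=-i\jx^{-N}\{\sq,\log l_2\}$. Let
\[
\bM=\Op\big(\sq_0+\diag(\sq_1,0)\big).
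\]
We claim that $\bM\bL_N-\bL\bM\in\Psi(\eps)$.

The terms containing $\bL^{(1)}$ belong to $\Psi(\eps)$, because $\bM$ has a scalar principal symbol. The terms containing $\bL^{(0)}$ add up to an element of $\Psi(\eps\varpi/\jx)$. The symbol of $-N\partial_j\Lambda^{-2}$ is $-i\partial_{\xi_j}\log\jx^N$. So this element has principal symbol
\[
-i\jx^{-N}\{\sq,\bl^{(0)}\}+\sq_1\begin{pmatrix}0&l_1\\l_2&0\end{pmatrix}=0\qquad(|\xi|\ge1).
\]
It therefore belongs to $\Psi(\eps\varpi/\jx^2)\subset\Psi(\eps)$, as claimed.

\emph{Step 3. Conclusion.} Take $\bS_N=\bM^*\bS\bM+C_1\Lambda^{-4}$. Modulo $\Psi(\jx^{-1/2})$, the first term has symbol $\sq_0^2s\ge c$. By Lemma \ref{calc}, $\bS_N\ge c$ if $C_1$ is large. The first term satisfies the required relation by Steps 1 and 2, since $\dot\bM\in\Psi(\eps)$. The second satisfies it because $F_0$ is skew-adjoint and commutes with $\Lambda$, while $\bL_N-F_0\in\Psi(\eps\jx^2)$.
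\end{proof}

\subsection{Proof of Theorem \ref{th1}}

\subsubsection{Energy estimate}

Let $E(U)=(\bS_Nu,u)$. Since $\bB^{-1}\in\Psi(\jx^{1/2})$, we have $|U|_{N-1}\lesssim|u|_0$. Thus $E\approx\cE_N^2$ on $\mathcal V$, with constants that depend only on the data of the theorem. Propositions \ref{propQL} and \ref{propS} give, for smooth $U\in\mathcal V$,
\begin{equation}\label{EE}
dE(U)F(U)\le\eps\,C(\cE_N(U)).
\end{equation}

\subsubsection{The regularized system}

Fix the parameters. Then $\vartheta\le C_*$, so $\bB$ and $\bB^{-1}$ have order zero, and $\cE_N(U)$ is comparable to $|U|_N$, with starred constants.

The formula of Proposition \ref{proplin} involves only fixed multipliers, regular coefficients and the operators of Proposition \ref{propG}. Hence $dF$ is regular in $\mathcal L(H^{s_0},L^2)$ for an absolute constant $s_0$. In the chain rule for at most $s$ derivatives, at most one argument receives more than $s/2$ of them. It follows that $F:H^s\to H^{s-s_0}$ is smooth, with derivatives bounded on bounded sets where $h^\pm\geq h_0/4$, for all integers $s\ge N_0$.

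Fix an integer $n_0$ with $2n_0>s_0$. For $0<\nu\le1$, the equation
\[
\dt U^\nu=F(U^\nu)-\nu\Lambda^{2n_0}U^\nu,\qquad U^\nu(0)=U^0,
\]
is semilinear parabolic. It has a local solution, continuous in $H^N$ and smooth for $t>0$. This solution continues as long as its $H^N$ norm is bounded and the depths are bounded below.

Write $E=(\mathbf Yv,v)$, with $v=\Lambda^NU$ and $\mathbf Y=\bB^*\bS_N\bB\ge c_*$. Then
\[
\re(\mathbf Y\Lambda^{2n_0}v,v)\ge c_*|v|_{n_0}^2-C_*|v|_{n_0}|v|_{n_0-1}\ge-C_*|v|_0^2 .
\]
Moreover, $d\mathbf Y(U)\Lambda^{2n_0}U$ is bounded on $L^2$ if $N_0$ is large. So, as long as $U^\nu\in\mathcal V$ and $\cE_N(U^\nu)\le C_0$, estimates \eqref{EE} and \eqref{FN} give
\[
\frac{d}{dt}E\le C\eps+C_*\nu,\qquad\frac d{dt}|U^\nu|_r\le C\eps,\qquad|\dt h^\pm|\le C\eps,\qquad\Big|\frac d{dt}\fd_R\Big|\le C ,
\]
where $C$ and $C_*$ depend on $C_0$.

Choose $C_0$ so that $E\le E(U^0)+1$ implies $\cE_N\le C_0/2$ on $\mathcal V$. Then choose $T$ small, and take $\nu\le\eps/C_*$. By continuity, the bounds $\cE_N\le C_0$, $|U^\nu|_r\le M+1$ and $h^\pm\ge h_0/2$ hold up to the time
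\[
T_\nu=\min\big(T/\eps,\ \inf\{t:\fd_R(U^\nu(t))=\kappa/2\}\big),
\]
and $T_\nu\ge T$.

\subsubsection{Convergence and uniqueness}

Let $Z=U^\nu-U^{\nu'}$. By Taylor's formula and interpolation, $\dt Z=dF(U^\nu)Z+g$, where, for some fixed $r'\le N/2$,
\[
|g|_0\le C_*(|Z|_{r'}^2+\nu+\nu')\le C_*(|Z|_0+\nu+\nu').
\]
Thus $v=\bB[U^\nu]Z$ solves $\dt v=\bL v+g'$, with $|g'|_0\le C_*(|v|_0+\nu+\nu')$. Apply Proposition \ref{propS} with $N=0$, and Gronwall's lemma to $(\bS_0v,v)$. This gives $|Z|_0\le C_*(\nu+\nu')$. With $\nu=\nu'=0$, the same argument proves uniqueness.

Along a subsequence, $T_\nu\to T^*$. The functions $U^\nu$ are uniformly Lipschitz in time with values in $H^{N-2n_0}$, and they converge in $H^{N-1}$ by interpolation. The limit solves \eqref{eq} on $[0,T^*]$. The bound on $\cE_N$ passes to the limit by weak lower semicontinuity. The final alternative passes to the limit by the continuity of $\fd_R$. \qed

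\subsection{Proof of Theorem \ref{th2}}

Where $a<0$, the row vectors $e_\pm=(\pm\sqrt{-a},\sqrt\gamma)$ are left eigenvectors of \eqref{symL}:
\[
e_\pm\bl=\big(-i\eps\tau\pm\sn\sqrt{-a\gamma}\big)e_\pm .
\]
The next lemma says that, for a bounded solution, the growing mode is half a derivative smoother than the data. In this subsection and the next, $k$ denotes the number $|\xi_0|$ or $|\xi_n|$.

Fix $\chi_*\in C_c^\infty(\R^{2d})$, with values in $[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $2/3$. The \emph{cutoff of radius $\varsigma$} at $(X_0,\xi_0)$ is
\[
\chi_*\Big(\frac{X-X_0}{\varsigma},\frac{\xi-\xi_0}{\varsigma k}\Big).
\]

\begin{lemma}\label{rigid}
Let $\ell\in\mathbb N$, $0\le s\le\ell+\frac14$, and let $N\ge N_1(d,\ell)$ be even. Let $U$ solve \eqref{eq} on $[0,k^{-1/4}]$, with $\cE_N(U)\le M$ and $h^\pm\ge h_0$. Assume that
\[
\theta(\xi_0)\le M,\qquad|u(0)|_s\le M,\qquad a[U(0)](X_0,\xi_0)\le-1/M .
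\]
There are $\varsigma,C,k_0$, depending only on $d,\ell,N,M,h_0$, with the following property. If $k\ge k_0$ and $\chi$ is the cutoff of radius $\varsigma$, then $a\le-1/(2M)$ on the support of $\chi$, and
\[
|\Op(\chi e_+)u(0)|_0\le Ck^{-s-1/2}.
\]
\end{lemma}

\begin{proof}
For $|\xi|\approx k$, the symbols $a$ and $\dot a$ satisfy the bounds of $S(1)$. So there is $\varsigma_0\leq1/2$ such that $a\le-1/(2M)$ on the support of the cutoff $\chi_0$ of radius $\varsigma_0$, for all $t\le k^{-1/4}$. Let $\chi_j$ be the cutoff of radius $2^{-j}\varsigma_0$, and set
\[
v_j^\pm=\Op(\chi_je_\pm)u,\qquad y_j^\pm=|v_j^\pm|_0,\qquad\sn_0=\sn(\xi_0),\qquad\lambda=\sn_0+\chi_0(\sn\sqrt{-a\gamma}-\sn_0).
\]
Note that $\sn_0\gtrsim k^{1/2}$. For $j\ge1$, equation \eqref{QL} gives
\[
\dt v_j^\pm=\Op(-i\eps\tau\pm\lambda)v_j^\pm+\bR_j^\pm u+\Op(\chi_je_\pm)f .
\]
The last term is $O(k^{-\ell-1})$ in $L^2$.

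The principal symbols cancel in $\bR_j^\pm$. Up to an operator of norm $O(k^{-\ell-1})$, it is therefore the quantization of a symbol supported in $\operatorname{supp}\chi_j$, of size
\[
1+\sn_0/k\lesssim k^{-1/2}\sn_0 .
\]
The matrix with rows $\chi_{j-1}e_\pm$ is uniformly invertible near this support. A finite parametrix then gives
\[
|\bR_j^\pm u|_0\lesssim k^{-1/2}\sn_0\,(y_{j-1}^++y_{j-1}^-)+k^{-\ell-1}.
\]

Since $\tau$ is real, the self-adjoint part of $\Op(-i\eps\tau)$ is bounded. The symbol $\lambda/\sn_0$ belongs to $S(1)$, is bounded below, and is constant outside $\operatorname{supp}\chi_0$. Taking a square root shows that $\re(\Op(\lambda)v,v)\ge c\,\sn_0|v|_0^2$ for $k$ large. Therefore, in the sense of distributions,
\[
\pm\frac d{dt}y_j^\pm\ge c\,\sn_0y_j^\pm-C\sn_0\big(k^{-1/2}(y_{j-1}^++y_{j-1}^-)+k^{-\ell-1}\big).
\]

Let $I_j=[0,2^{-j}k^{-1/4}]$ and $Y_j=\sup_{I_j}(y_j^++y_j^-)$. We integrate the inequality for $y_j^+$ backward from the end of $I_{j-1}$, and the one for $y_j^-$ forward from $0$. We have $\sn_0k^{-1/4}\gtrsim k^{1/4}$, $y_j^+\lesssim1$ and $y_j^-(0)\lesssim k^{-s}$. Hence
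\[
\sup_{I_j}y_j^+\lesssim e^{-ck^{1/4}}+k^{-1/2}Y_{j-1}+k^{-\ell-1},\qquad
\sup_{I_j}y_j^-\lesssim k^{-s}+k^{-1/2}Y_{j-1}.
\]
Starting from $Y_0\lesssim1$, we obtain $Y_j\lesssim k^{-j/2}+k^{-s}$, and so $Y_{2\ell+1}\lesssim k^{-s}$. The first inequality with $j=2\ell+2$ proves the lemma.
\end{proof}

We now prove the theorem. Choose $\xi_n$ with $k(X_n,\xi_n)=k_n$ that maximizes $(\omega\cdot\xi)^2$. Then $k=|\xi_n|$ satisfies $k_n\le k\lesssim k_n$, and $\theta(\xi_n)\lesssim1$. By \eqref{syma}, $a[U_n^0](X_n,\xi_n)\le-c$ for large $n$.

Fix $\varphi$ with $\widehat\varphi\in C_c^\infty$ and $|\varphi|_0=1$, and let
\begin{equation}\label{packet}
\varphi_n(X)=k^{d/4}\varphi\big(k^{1/2}(X-X_n)\big)e^{i\xi_n\cdot X}.
\end{equation}
Let $\chi$ be a cutoff of fixed radius at $(X_n,\xi_n)$, and let $g$ be such that $\chi g\in S(1)$. By Taylor's formula, for large $n$,
\begin{equation}\label{packet2}
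\Op(\chi g)\varphi_n=g(X_n,\xi_n)\varphi_n+O_{L^2}(k^{-1/2}),\qquad\Op(\chi g)\overline{\varphi_n}=0 .
\end{equation}
With $s=\ell+\frac14$, set
\[
\widetilde U_n^0=U_n^0+\big(0,\ k^{-s}\Lambda^{-N}\re\varphi_n\big).
\]
Then $|\widetilde U_n^0-U_n^0|_{N+\ell}\lesssim k^{-1/4}$, and $a[\widetilde U_n^0](X_n,\xi_n)\le-c/2$. The corresponding good unknown is
\[
u(0)=\bB[\widetilde U_n^0]\Lambda^NU_n^0+(0,\ k^{-s}\re\varphi_n).
\]
The first term is bounded in $H^{\ell+1}$, and the second in $H^s$.

Suppose that a subsequence has bounded solutions on $[0,k_n^{-1/4}]$. Their depths stay above $h_0/2$ for large $n$, so Lemma \ref{rigid} gives $|\Op(\chi e_+)u(0)|_0\lesssim k^{-s-1/2}$. But \eqref{packet2} gives
\[
|\Op(\chi e_+)u(0)|_0\ge ck^{-s}-Ck^{-\ell-1}.
\]
This is a contradiction for large $n$. \qed

\subsection{Proof of Theorem \ref{th3}}

Consider a solution with $\cE_N$ bounded and depths bounded below. Duhamel's formula and \eqref{FN} give $|U(t)-e^{tF_0}U(0)|_r\le C\eps t$. By Proposition \ref{propG}, $\omega=(r_+^2+r_-^2)\nabla\psi+O(\eps)$. Hence, uniformly in $X$,
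\begin{equation}\label{closelin}
\omega=\omega_\lin+O(\eps+\eps t),\qquad\fs^2=|\omega|^2+O(\eps),\qquad J,\ \fa=1+O(\eps).
\end{equation}

\emph{First part.} Apply Theorem \ref{th1} with $\kappa/2$ in place of $\kappa$. From \eqref{Kpoly}, \eqref{closelin} and $2y\le1+y^2$, we get, for $t\le\min(T^*,T_0/\eps)$,
\[
\fK\ge1-\sqrt\Upsilon\,\fs^2-C\eps\ge\kappa/2-C(\eps+\eps t).
\]
If $\eps\le\eps_0$ and $\eps t\le T'$, with $\eps_0$ and $T'$ small, the margin stays above $\kappa/3$. It thus never reaches $\kappa/4$, and $T^*\ge T'/\eps$. If $\eps\ge\eps_0$, then $T^*\ge T\ge\eps_0T/\eps$.

\emph{Second part.} We place a wave packet where the criterion is going to fail. Its action is almost conserved, and this contradicts Lemma \ref{rigid}. We drop some indices $n$.

Let $k=\sqrt\Bo$, and let $\xi_n$ have length $k$ and be parallel to $\omega_\lin(t_n,X_n)$. The hypothesis implies $\Upsilon\ge c$, so $\delta k\gtrsim\eps^{-2}$. Thus $k\to\infty$, and $\varpi\lesssim\eps k$ for $|\xi|\approx k$. Choose $\alpha_n\to0$ with $\alpha_n^2\gg k^{-1/2}+\eps t_n$. With $\varphi_n$ as in \eqref{packet}, set
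\[
z_n=\alpha_n\re\big((1,i)\varphi_n\big),\qquad\widetilde U_n^0=U_n^0+\Lambda^{-N}\bB[U_n^0]^{-1}z_n .
\]
Then $|\widetilde U_n^0-U_n^0|_s\lesssim\alpha_nk^{s-N+1/2}$ for $s=r$, $N-\frac12$ and $N+\frac12$. For $N$ large, the good unknown of $\widetilde U_n^0$ is therefore
\begin{equation}\label{u0}
u(0)=\bB[U_n^0]\Lambda^NU_n^0+z_n+O_{L^2}(k^{-1}),
\end{equation}
and the first term is bounded in $H^{1/2}$. In particular $\cE_N(\widetilde U_n^0)$ is bounded.

Suppose that a subsequence has bounded solutions on $[0,t_n+1]$. By \eqref{syma} and \eqref{closelin},
\[
a[U(t_n)](X_n,\xi_n)=1-\sqrt\Upsilon\,|\omega_\lin(t_n,X_n)|^2+o(1)\le-c .
\]
Lemma \ref{rigid}, applied from the time $t_n$ with $s=\ell=0$, provides a cutoff $\chi$ such that
\[
|\Op(\chi e_+)u(t_n)|_0\lesssim k^{-1/2}.
\]
Write $u=(u_1,u_2)$ and consider
\[
\mathcal Q(t)=\im\big(\Op(\chi)u_1,\Op(\chi)u_2\big)=(\mathbf Qu,u),\qquad\mathbf Q=\tfrac i2\,\mathbb J\,\Op(\chi)^*\Op(\chi).
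\]

By \eqref{packet2} and \eqref{u0}, $|\mathcal Q(0)|\ge c\alpha_n^2-Ck^{-1/2}$.

At the time $t_n$ we use the identity $\im(e_+v\,\overline{e_-v})=2\sqrt{-a\gamma}\,\im(v_1\overline{v_2})$, valid for $v\in\mathbb C^2$. With the symbolic calculus, it gives
\[
\mathcal Q(t_n)=\im\Big(\Op(\chi e_+)u,\ \Op\Big(\frac{\chi e_-}{2\sqrt{-a\gamma}}\Big)u\Big)+O(k^{-1})=O(k^{-1/2}).
\]

Finally, $\mathbf Q\in\Psi(\sw)$ with $\sw=\min(\jx/k,k/\jx)^2$, and $\bL\in\Psi(\varpi+\eps\jx)$. The matrix $i\mathbb J\bl=\eps\tau\mathbb J-i\sn\diag(a,\gamma)$ is skew-Hermitian, whatever the sign of $a$. Therefore
\[
\mathbf Q\bL_N+\bL_N^*\mathbf Q\in\Psi\big(\sw\,(\eps+\varpi/\jx)\big)\subset\Psi(\eps),
\]
and \eqref{QL} gives $|\mathcal Q(t_n)-\mathcal Q(0)|\lesssim\eps t_n$.

These three estimates imply $\alpha_n^2\lesssim k^{-1/2}+\eps t_n$, contrary to the choice of $\alpha_n$. \qed

\section{Applications}\label{s6}

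In this section the data are bounded in a Sobolev space of sufficiently high index, and $h^\pm\ge h_0$.

\subsection{Weak surface tension}

Suppose that $\Upsilon\le M$ and that $\mu\Bo$ is large. This means that the capillary length is small compared with the depths. By \eqref{Kpoly},
\[
(1+y^2)\,\fK=J\fa-\Upsilon\fs^4+(y-\sqrt\Upsilon\fs^2)^2+O\big((\mu\Bo)^{-1/2}\big).
\]
If $J\fa-\Upsilon\fs^4\ge\kappa$ everywhere, then $\fK\ge c$ and Theorem \ref{th1} applies. If $J\fa-\Upsilon\fs^4\le-\kappa$ at one point and $\Bo\to\infty$, take $y=\max(\sqrt\Upsilon\fs^2,\sqrt{\kappa/2})$. Then $\fK\le-c$ at a wavenumber $k\gtrsim\sqrt\Bo$, and Theorem \ref{th2} applies. The sharp criterion is thus
\[
J\fa>\Upsilon\fs^4\quad\text{at every point},
\]
which is \eqref{KCdeep}.

The dimensionless form of \eqref{LC} is $\inf\fa>\Upsilon\,\mathfrak e^2\,|J|_\infty^3\,|\omega|_\infty^4$, where $\mathfrak e$ is the operator norm defined in \cite[\S5.1]{L}. Testing that norm on high frequency wave packets near spatial infinity shows that $\mathfrak e\ge1$. Since $\fs\le J|\omega|$, condition \eqref{LC} implies ours.

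\subsection{The practical criterion}

It is proposed in \cite{L} to regard a wave as stable when $\Upsilon\ll1$ and as unstable when $\Upsilon\gg1$. The first half of this rule holds on the time scale $1/\eps$, by Theorem \ref{th3}, provided $\inf\fa\geq c$ initially and $\eps$ is small or $\mu\Bo$ is large.

For the second half, assume $\Upsilon_n\to\infty$ and $\fs(X_n)\ge c_0>0$. Take $y_n=c_0^2\sqrt{\Upsilon_n}$ in \eqref{Kpoly}. Then $\fK\le-1+o(1)$, $k_n\ge y_n\to\infty$, and $\sqrt{\Upsilon_n}\,y_n=y_n^2/c_0^2$. Theorem \ref{th2} applies, so such waves are indeed unstable.

\subsection{Shallow water with stronger surface tension}

Fix $\eps$, $\rho^->0$ and two finite depths. Let $\Bo\to\infty$ and $\mu\Bo\to0$. At the wavenumber $k=\Bo^{1/4}$,
\[
\fK=1-\frac{\eps^2\rho^+\rho^-|\omega|^2}{\rho^+h^-+\rho^-h^+}+o(1).
\]
The positivity of the leading term is the hyperbolicity condition of the two-layer shallow water equations. If it is negative at one point, for instance for $\zeta^0=0$ and a large $\psi^0$, then Theorem \ref{th2} applies to the full Euler equations.

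In this regime $\Upsilon\to0$ and $\fa\to1$, so \eqref{LC} holds for all bounded data. That criterion alone therefore cannot give the bounds of Theorem \ref{th1} uniformly in both $\mu$ and $\Bo$. The hyperbolicity condition, which \cite{L} assumes separately when justifying the shallow water model, is part of the stability criterion itself.

\end{document}
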